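\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Copt}{C_{\mathrm{opt}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}

\title{Decomposing edge-coloured complete graphs into rainbow spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study decompositions of edge-coloured complete graphs into rainbow spanning trees, that is, spanning trees with no repeated colour. Kaneko, Kano and Suzuki conjectured that $\lfloor n/2\rfloor$ such trees can be packed into any properly edge-coloured $K_n$ with $n\geq 5$. The best previous bound was $(1-o(1))n/2$. We prove the conjecture for all large $n$. Moreover, the colouring need not be proper: it is enough that no colour appears more than $n/2$ times, a condition which is also necessary when $n$ is even. This settles, for large $n$, a conjecture of Suzuki as well.
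\end{abstract}

\section{Introduction}

A subgraph of an edge-coloured graph is \emph{rainbow} if no two of its edges have the same colour. The complete graph $K_n$ has room for at most $\lfloor n/2\rfloor$ edge-disjoint spanning trees. For which colourings can all of these trees be rainbow? Brualdi and Hollingsworth~\cite{BH} conjectured that they can be if $n\geq 6$ and every colour class is a perfect matching. Kaneko, Kano and Suzuki~\cite{KKS} made the same conjecture for all proper colourings with $n\geq 5$ (see also~\cite{GKMO,MPS}).

A linear number of trees was found by Horn~\cite{Horn} when the colour classes are perfect matchings, and then for all proper colourings by Balogh, Liu and Montgomery~\cite{BLM} and by Pokrovskiy and Sudakov~\cite{PS}, who obtained $n/10^{12}$ and $n/10^6$ trees respectively. Montgomery, Pokrovskiy and Sudakov~\cite{MPS} raised this to $(1-o(1))n/2$. Glock, K\"uhn, Montgomery and Osthus~\cite{GKMO} then proved the Brualdi--Hollingsworth conjecture for large $n$, even with isomorphic trees. Their proof needs the colour classes to be perfect matchings, and they asked for an extension to all proper colourings.

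A weaker assumption is that each colour appears at most $n/2$ times. Here Akbari and Alipour~\cite{AA} found two trees, Carraher, Hartke and Horn~\cite{CHH} found $\Omega(n/\log n)$, and very recently Xu~\cite{Xu} found $(1-o(1))n/2$. In~\cite{GKMO}, a full decomposition was thought unlikely to exist in this generality. We show that it does exist.

\begin{theorem}\label{main}
Let $n$ be sufficiently large. If $K_n$ is edge-coloured so that each colour appears at most $n/2$ times, then it contains $\lfloor n/2\rfloor$ edge-disjoint rainbow spanning trees.
\end{theorem}

In particular, the Kaneko--Kano--Suzuki conjecture holds for large $n$. Our proof says nothing about small $n$, and our trees need not be isomorphic. For even $n$ the trees use every edge, so the bound on the colour classes is necessary. Theorem~\ref{main} also confirms a conjecture of Suzuki~\cite[Section~2.3]{Suz} for large complete graphs.

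\begin{cor}
Let $k$ be sufficiently large. Every edge-coloured $K_{2k}$ decomposes into $k$ spanning trees so that each colour with $a$ edges appears $\lfloor a/k\rfloor$ or $\lceil a/k\rceil$ times in every tree.
\end{cor}

To see this, split each colour class into classes of size $k$ and at most one smaller class, and apply Theorem~\ref{main}.

We prove Theorem~\ref{main} by the absorbing method (see~\cite{RRS}). We set aside a very sparse reservoir of edges together with an absorber, and remove rainbow spanning trees from the rest until only $O(n\log^6n)$ edges are left. We cover these edges with help from the reservoir, and absorb what remains of the reservoir.

Three ideas come from earlier work on this problem. The choice of a single tree in Lemma~\ref{almost}, by sampling from merged colour classes and applying matroid intersection, appears in the work of Xu~\cite{Xu}; we run the process for longer by tracking the Laplacian. Absorbing edges through monochromatic sets, any one edge of which completes a given tree, is due to Glock, K\"uhn, Montgomery and Osthus~\cite{GKMO}. Giving heavily used vertices low degree in later trees follows~\cite{BLM}. Our main task is to build absorbers when the colour classes have arbitrary shapes and unequal sizes.

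\medskip

\noindent\textbf{Organisation:} Section~\ref{sec-pre} contains our tools and three main lemmas, from which we deduce Theorem~\ref{main}. Two of these lemmas are proved in Section~\ref{sec-bal}. The third, which gives the absorber, is proved in Section~\ref{sec-abs}, after preparations in Sections~\ref{sec-path} and~\ref{sec-ext}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Preliminaries}\label{sec-pre}

\noindent\textbf{Notation.} We work on a fixed set $V$ of $n$ vertices, where $n$ is large, and identify graphs with their edge sets. All asymptotic estimates are uniform, depending only on $n$. Throughout,
\[
k=\lfloor n/2\rfloor,\quad D=\lceil\log^2n\rceil,\quad s=\lceil\log^6n\rceil,\quad t=\lceil\log^{11}n\rceil,\quad \rho=\frac{\log^4n}{n}.
\]
For a graph $G$, we write $e(G)$ for its number of edges and $\rk(G)$ for the size of a largest forest in it. We write $G_c$ and $G_J$ for the subgraphs formed by the edges with colour $c$, and with colour in the set $J$. A \emph{weighting} $x$ gives each pair of vertices a non-negative weight, and $x(G)$ is the total weight of $G$. Its Laplacian is
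\[
L(x)=\sum_{uv}x(uv)(\mathbf 1_u-\mathbf 1_v)(\mathbf 1_u-\mathbf 1_v)^{\mathsf T},
\]
and $L(G)$ is the Laplacian of the indicator function of $G$. Let $\Pi$ be the orthogonal projection onto the vectors with sum zero, and let $\|\cdot\|$ be the operator norm. Note that $L(K_n)=n\Pi$ and $\|L(G)\|\leq 2\Delta(G)$.

\medskip

Besides Hall's theorem and the Chernoff--Hoeffding bounds, we use three results. They are due to Edmonds~\cite{Edm} (see~\cite[Corollary~41.12b]{Sch}), Rado~\cite{Rado} and Tropp~\cite{Tropp}, respectively.

\begin{theorem}\label{edmonds}
Let $r_1,r_2$ be the rank functions of two matroids on a finite set $E$. If $x\colon E\to[0,\infty)$ satisfies $x(S)\leq\min\{r_1(S),r_2(S)\}$ for all $S\subseteq E$, then there is a random common independent set which contains each $e\in E$ with probability $x(e)$.\hfill\qed
\end{theorem}

\begin{theorem}\label{rado}
A finite family of subsets of a matroid has an independent transversal if the union of any $j$ of the subsets has rank at least $j$, for every $j$.\hfill\qed
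\end{theorem}

\begin{theorem}\label{tropp}
Let $X_1,X_2,\ldots$ be a finite martingale difference sequence of real symmetric $n\times n$ matrices. Suppose that always $\|X_i\|\leq b$ and $\|\sum_i\E(X_i^2\mid\text{past})\|\leq\sigma^2$. Then the probability that some partial sum has norm at least $a$ is at most $2n\exp\bigl(-a^2/(2\sigma^2+2ab/3)\bigr)$.\hfill\qed
\end{theorem}

For independent positive semidefinite matrices of norm at most $b$ whose expected sum has norm at most $3$, we may centre the matrices and take $\sigma^2=3b$. Thus,
\begin{equation}\label{conc}
\parbox{0.85\textwidth}{if $b=O(1/\log^2n)$ and $a>0$ is fixed, then such a sum is within $a$ of its mean with probability $1-n^{-\omega(1)}$.}
\end{equation}

To state our main lemmas, we need the following definitions.

\begin{defn}
An edge-coloured graph is \emph{$j$-admissible} if it has exactly $j(n-1)$ edges and at most $j$ edges of each colour.
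\end{defn}

To \emph{merge} the colours of a $j$-admissible graph, we repeatedly unite two classes with at most $j$ edges in total, for as long as possible. Afterwards, at most one class has at most $j/2$ edges. Classes of size $j$ are unchanged, and a subgraph which is rainbow after merging was rainbow before.

\begin{defn}
Let $G$ be $k$-admissible with $\delta(G)\geq n-2$, and let $M\subseteq G$ have at most $k/\log n$ edges. The pair $(G,M)$ is \emph{prepared} if every colour of $G$ has more than $k/2$ edges, except that, when $M$ is empty, one colour may have between $k/\log n$ and $k/2$ edges. A \emph{quota} for $G$ is a vector of integers $(y_c)$ with sum $t(n-1)$ such that $|y_c-te(G_c)/k|<1$ for each colour $c$.
\end{defn}

Such a graph $G$ has at most $2n$ colours, and it has a quota by rounding. Every quota satisfies
\begin{equation}\label{quota}
y_c\leq t\qquad\text{and}\qquad e(G_c)-y_c\leq k-t.
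\end{equation}

\begin{defn}
A subgraph $H\subseteq G$ is a \emph{sample} of $G$ if $e(H_c)=(1\pm10^{-3})\rho e(G_c)$ for each colour $c$, and $\|L(H)/(\rho k)-2\Pi\|\leq10^{-3}$.
\end{defn}

Every sample has maximum degree at most $2\log^4n$. Our reservoir is a union of samples. The first lemma gives an absorber which works whenever the number of reservoir edges spent in each colour equals the quota.

\begin{lemma}\label{absorb}
Let $(G,M)$ be prepared, with a quota $(y_c)$. Then there are edge-disjoint samples $H_1,\ldots,H_{s+t}$ with union $R$, an integer $m=o(n)$, and a graph $A$ with $R\subseteq A\subseteq G\setminus M$, such that

(i) $\Delta(A)=o(n)$ and $G\setminus A$ is $(k-t-m)$-admissible, and

(ii) if $R'\subseteq R$ has exactly $y_c$ edges of each colour $c$, then $A\setminus R'$ decomposes into $m$ rainbow spanning trees.
\end{lemma}

The second lemma finds almost all of our trees.

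\begin{lemma}\label{almost}
Let $j\geq s$, and let $G$ be $j$-admissible with $\|L(G)/j-2\Pi\|\leq1/16$. Then $G$ decomposes into $j-s$ rainbow spanning trees and an $s$-admissible graph with maximum degree at most $3s$.
\end{lemma}

The third lemma covers the leftover edges while spending exactly the quota.

\begin{lemma}\label{cover}
Let $(G,M)$ be prepared, with a quota $(y_c)$ and edge-disjoint samples $H_1,\ldots,H_{s+t}$ with union $R$. Let $\Lambda$ be an $s$-admissible graph, edge-disjoint from $R$ and coloured with colours of $G$, such that $\Delta(\Lambda)\leq3s$. Suppose that at most $s$ edges of $\Lambda$ are marked. Then, for some $R'\subseteq R$ with exactly $y_c$ edges of each colour $c$, the graph $\Lambda\cup R'$ decomposes into $s+t$ rainbow spanning trees, each with at most one marked edge.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
If $n$ is odd, delete a matching with $k$ edges. For either parity we now have a $k$-admissible graph $G$ with $\delta(G)\geq n-2$. Merge its colours, and call the resulting colouring $\chi$. If some class has fewer than $k/\log n$ edges, let $M$ be this class; otherwise, let $M=\emptyset$. Call the colours outside $M$ \emph{ordinary}. They cover more than $k(n-2)$ edges, so there are at least $n-1$ of them. We can therefore recolour $M$ with ordinary colours so that $G$ remains $k$-admissible. Then $(G,M)$ is prepared. Choose a quota and apply Lemma~\ref{absorb}.

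Let $j=k-t-m$. As $e(M)\leq j$, the graph $G\setminus A$ is also $j$-admissible under $\chi$. Its complement has maximum degree $o(n)$, so $\|L(G\setminus A)/j-2\Pi\|=o(1)$. By Lemma~\ref{almost}, applied with $\chi$, it decomposes into $j-s$ rainbow spanning trees and an $s$-admissible graph $\Lambda$ with $\Delta(\Lambda)\leq 3s$.

Mark the at most $s$ edges of $\Lambda\cap M$, and give them ordinary colours so that $\Lambda$ remains $s$-admissible. Lemma~\ref{cover} gives $R'\subseteq R$ and a decomposition of $\Lambda\cup R'$ into $s+t$ spanning trees. Each has at most one edge of $M$, and so is rainbow under $\chi$. Finally, $A\setminus R'$ avoids $M$ and decomposes into $m$ rainbow spanning trees. In total, we have $(j-s)+(s+t)+m=k$ trees.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Rainbow trees from balanced weightings}\label{sec-bal}

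Call a weighting $x$ \emph{balanced} if its total weight is $n-1$ and $\|L(x)-2\Pi\|\leq1/4$. Before proving Lemmas~\ref{almost} and~\ref{cover}, we show that such weightings satisfy the rank inequalities for forests with room to spare.

\begin{prop}\label{slack}
Let $x$ be balanced.

(i) Let the largest component of a graph $E$ have $\ell$ vertices. If $\ell\leq n/2$, then $x(E)\leq0.7\rk(E)$. Otherwise, $x(E)\leq\rk(E)-0.3(n-\ell)$.

(ii) Suppose the support of $x$ is coloured so that each colour has weight at most $1$. Then there is a random rainbow spanning tree which contains each edge $e$ with probability $x(e)$, and which always uses every colour of weight $1$.
\end{prop}

\begin{proof}
Every weighted degree lies between $1.74$ and $2.25$. For $S\subseteq V$, the weight between $S$ and $V\setminus S$ is
\[
\mathbf 1_S^{\mathsf T}L(x)\mathbf 1_S\geq1.75\|\Pi\mathbf 1_S\|^2=1.75|S|(1-|S|/n).
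\]
Hence the weight inside $S$ is at most $(0.25+0.875|S|/n)|S|$. For $2\leq|S|\leq n/2$ this is at most $0.7(|S|-1)$, as it is at most $0.35|S|$ when $|S|<56$ and at most $0.6875|S|$ otherwise. If $|S|>n/2$, then the pairs meeting $V\setminus S$ have weight at least $(1.74+0.875)(n-|S|)/2\geq1.3(n-|S|)$. The weight inside $S$ is then at most $|S|-1-0.3(n-|S|)$. Summing over the components of $E$ gives (i).

For (ii), apply Theorem~\ref{edmonds} to the matroid of forests and the matroid of rainbow sets. The resulting random rainbow forest has $n-1$ edges on average, so it is always a spanning tree. Similarly, it always uses each colour of weight $1$.
\end{proof}

The first part of the next proposition is a standard spectral sparsification argument (compare~\cite{SS}). Given a prepared pair $(G,M)$, call $X\subseteq G$ \emph{thin} if $\Delta(X)\leq3n/\log n$ and $e(X_c)\leq3e(G_c)/\log n$ for every colour $c$.

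\begin{prop}\label{samples}
Let $(G,M)$ be prepared.

(i) If $X$ is thin, then keeping each edge of $G\setminus X$ independently with probability $\rho$ gives a sample with probability $1-n^{-\omega(1)}$.

(ii) Let $H$ be a sample. If $x$ spreads a weight of $(1+o(1))e(G_c)/k$ evenly over $H_c$ for each colour $c$, then $\|L(x)-2\Pi\|\leq1/100$.
\end{prop}

\begin{proof}
We have $\rho e(G_c)=\Omega(\log^3n)$ and $\|L(G\setminus X)/k-2\Pi\|=o(1)$, so (i) follows from Chernoff's bound and~\eqref{conc}. In (ii), each edge of $H$ has weight $(1\pm0.002)/(\rho k)$. Thus $L(x)$ lies between $0.998L(H)/(\rho k)$ and $1.002L(H)/(\rho k)$ in the semidefinite order.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{almost}]
Let $G^j=G$. Suppose that $i>s$, that $G^i$ is $i$-admissible, and that $N_i=L(G^i)/i$ satisfies
\begin{equation}\label{track}
\|N_i-2\Pi\|\leq1/8.
\end{equation}
For this step only, merge the colours of $G^i$. From each class $Q$, draw $D$ edges independently and uniformly, each draw adding $|Q|/(iD)$ to the weight of the edge drawn. The resulting weighting $x$ gives weight $|Q|/i$ to each class $Q$, and $\E L(x)=N_i$. By~\eqref{conc}, $x$ is balanced with probability $1-n^{-\omega(1)}$. As $\Delta(G^i)\leq2.125i$ and at most one class has at most $i/2$ edges, the expected number of draws containing a given vertex is at most $6D$. So, with probability $1-n^{-\omega(1)}$, no vertex is in more than $12D$ draws.

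Condition on both events, and choose a tree $T_i$ using Proposition~\ref{slack}(ii). It uses every colour with $i$ edges, so $G^{i-1}=G^i\setminus T_i$ is $(i-1)$-admissible. We have $\|L(T_i)\|\leq24D$. Since always $\|L(x)\|\leq2n$, we also have $\|\E L(T_i)-N_i\|\leq n^{-2}$, where the expectation is conditional on the earlier steps. Repeat this until $i=s$ or~\eqref{track} fails.

Now, $N_{i-1}-N_i=(N_i-L(T_i))/(i-1)$ is within $n^{-2}$ of
\[
X_i=\frac{\E L(T_i)-L(T_i)}{i-1}.
\]
Set $X_i=0$ once the process has stopped. Then $X_j,\ldots,X_{s+1}$ are martingale differences with $\|X_i\|\leq24D/(i-1)$. Theorem~\ref{tropp} applies with $b=O(D/s)$ and $\sigma^2=O(D^2/s)=O(1/\log^2n)$, so with high probability all the partial sums have norm below $1/32$. In this case~\eqref{track} never fails. We thus reach $G^s$, and~\eqref{track} gives $\Delta(G^s)\leq3s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{cover}]
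The $i$th tree will lie in $\Lambda\cup H_i$. At any stage, let $j$ be the number of trees still to be chosen, and let $z_c$ be $e(\Lambda_c)+y_c$ minus the number of chosen trees using the colour $c$. Then $\sum_cz_c=j(n-1)$. We maintain $z_c\leq j$, which holds initially by~\eqref{quota}. While at most $3s\log^3n=o(t/\log n)$ trees have been chosen, we have
\begin{equation}\label{demand}
z_c/j=(1+o(1))e(G_c)/k.
\end{equation}

We first cover $\Lambda$, one tree at a time. If some marked edge is uncovered, let $\Lambda'$ consist of one such edge. Otherwise, let $\Lambda'$ consist of all the uncovered edges of $\Lambda$. Give each edge of $\Lambda'$ the weight $\lambda=1/(s\log^2n)$. For each $c$, spread the weight $z_c/j-\lambda e(\Lambda'_c)$ evenly over the edges of colour $c$ in the next sample. As $\lambda e(\Lambda'_c)\leq1/\log^2n$ and $\|\lambda L(\Lambda')\|=o(1)$, this weighting is balanced by~\eqref{demand} and Proposition~\ref{samples}(ii). By Proposition~\ref{slack}(ii), its support contains a rainbow spanning tree which has at least $\lambda e(\Lambda')>0$ edges of $\Lambda'$ and uses every colour with $z_c=j$. Choose this tree. The marked edges are covered within $s$ steps, and then each step covers at least a $\lambda$-fraction of what remains. Hence $\Lambda$ is covered within $3s\log^3n$ steps.

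We choose the remaining $j$ trees simultaneously. In each of the $j$ unused samples, spread the weight $z_c/j$ evenly over the edges of colour $c$, for each $c$. Each sample then has a balanced weighting. Consider two matroids on the union of these samples. In the first, a set is independent if it meets each sample in a forest. In the second, a set is independent if it meets each sample in a rainbow set and has at most $z_c$ edges of each colour $c$. The rank of a set $S$ in the second matroid is
\[
\sum_c\min\bigl\{z_c,\ |\{i:S\cap(H_i)_c\neq\emptyset\}|\bigr\}.
\]
Our weights satisfy both sets of rank inequalities, so Theorem~\ref{edmonds} gives a common independent set of size $j(n-1)=\sum_cz_c$. It consists of $j$ rainbow spanning trees, which together use each colour $c$ exactly $z_c$ times. Thus exactly $y_c$ edges of $R_c$ have been used overall.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

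\section{Short rainbow paths}\label{sec-path}

For the rest of the paper, fix a prepared pair $(G,M)$. To build the absorber we must join prescribed vertices by short rainbow paths. This is hardest when most colour classes are close to stars, so we distinguish three types of colouring.

Let $d_c(v)$ be the degree of $v$ in $G_c$. We say that $v$ \emph{owns} $c$ if $d_c(v)\geq0.6k$; no colour has two owners. For each owner $v$, fix a colour $\kappa(v)$ maximising $d_c(v)$, and call $v$ a \emph{strong} owner if $d_{\kappa(v)}(v)\geq k-n^{0.9}$.

\begin{defn}
The graph $G$ has \emph{type~I} if all but at most $n^{0.45}$ vertices are strong owners, \emph{type~III} if more than $n/100$ vertices are not owners, and \emph{type~II} otherwise.
\end{defn}

\begin{defn}
A \emph{bridge} is a path with one or two edges, whose ends $w,w'$ are owners, such that $\kappa(w)$, $\kappa(w')$ and the colours of its edges are all distinct. These colours form its \emph{palette}. A family of bridges is \emph{separated} if their vertex sets are disjoint and their palettes are disjoint.
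\end{defn}

\begin{prop}\label{bridges}
Let $G$ have type~II, and let $X\subseteq G$ have at most $n^{1.1}$ edges. Then $G\setminus X$ contains $\lceil n^{0.992}\rceil$ separated families of $\lceil n^{0.2}\rceil$ bridges each, with all the bridges edge-disjoint.
\end{prop}

\begin{proof}
Choose the bridges greedily. To find the next one, delete $X$ and the edges of all earlier bridges. Delete also every edge which meets a bridge of the current family, has a colour in one of its palettes, or meets an owner of such a colour. This removes $O(n^{1.2})$ edges. Suppose that no bridge remains.

Let $V_0$ be the set of non-owners. Call a remaining edge \emph{foreign} if it has no end $w\notin V_0$ for which its colour is $\kappa(w)$. No foreign edge joins two owners, as it would be a bridge. Suppose some $z\in V_0$ has at least $0.7k$ foreign edges to owners. Then at least $0.07k^2$ ordered pairs $zw,zw'$ of these edges have different colours. For at most $2n$ of the pairs, $zw$ has colour $\kappa(w')$ or $zw'$ has colour $\kappa(w)$, and any other pair is a bridge. So there is no such $z$. As $|V_0|\leq n/100$, at most $0.1k|V_0|$ edges lie inside $V_0$. Therefore,
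\[
k(n-1)-O(n^{1.2})\leq\sum_{w\notin V_0}d_{\kappa(w)}(w)+0.8k|V_0|\leq kn-n^{0.45}\cdot n^{0.9},
\]
where the last step holds as $G$ does not have type~I. This is a contradiction.
\end{proof}

Our paths will be found in the part of $G$ which is still unused. Call $G'\subseteq G$ \emph{ample} if $G\setminus G'$ is thin and every $S\subseteq V$ spans at most $n^{0.995}|S|$ non-edges of $G'$. An edge of colour $c$ containing $v$ is \emph{light at $v$} if $d_c(v)\leq n^{0.9}$, and \emph{heavy at $v$} otherwise.

\begin{lemma}\label{link}
Let $G'$ be ample, let $C$ be a set of colours and let $Z\subseteq V$, with $|C|,|Z|\leq n^{0.999}$. Call $h\in Z$ \emph{open} if at least $n/300$ edges of $G'$ are light at $h$ and have colours outside $C$. In each of the following cases, $G'$ contains a rainbow path of length at most $3D$, with no colour in $C$ and no internal vertex in $Z$:

(i) from any open vertex $h_1$ to $Y\setminus Z$, for any $Y\subseteq V$ with $|Y|\geq n/4$;

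(ii) between any two distinct open vertices $h_1,h_2$, if $G$ has type~III.
\end{lemma}

\begin{proof}
Let $i=1$ in (i), and $i\in\{1,2\}$ in (ii). Choose $h_iw_i$ uniformly from the edges witnessing that $h_i$ is open, and let $W_i$ consist of $w_i$ and $D-1$ uniformly random vertices. Make all choices independently, and let $W=\bigcup_iW_i$. Each chosen vertex takes any given value with probability at most $300/n$. So a pair of chosen vertices is an edge of a given colour with probability $O(1/n)$, while $h_iw_i$ has a given colour with probability $O(n^{-0.1})$. By union bounds and Hoeffding's inequality, the following hold with high probability.
\begin{itemize}
\item The chosen vertices are distinct and lie outside $Z$, and $G'[W]$ is complete and has no colour in $C$.
\item Among the edges of $G'[W]$ and the edges $h_iw_i$, any two vertex-disjoint edges have different colours. Thus every properly coloured path made of these edges is rainbow.
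\item For each $w\in W_i$ and each colour $c$, at most $(d_c(w)/n+o(1))D$ edges of colour $c$ join $w$ to $W_i$.
\item In (i), $|W_1\cap Y|\geq D/5$. In (ii), each $W_i$ contains at least $D/200$ non-owners.
\end{itemize}

Take a maximal tree in $G'[W_i]$, rooted at $w_i$, in which every path from the root is properly coloured even when preceded by $h_iw_i$. Let $S_i$ be its vertex set. For $z\in S_i$, let $\phi(z)$ be the last colour on this path from $h_i$ to $z$. By maximality, all edges from $z$ to $W_i\setminus S_i$ have colour $\phi(z)$.

Call a vertex of $S_i$ \emph{free} if it ends two properly coloured paths from $h_i$ within $S_i\cup\{h_i\}$, both starting with $h_iw_i$, whose last colours differ. Suppose that no vertex of $S_i$ is free. Then each edge $zz'$ inside $S_i$ has colour $\phi(z)$ or $\phi(z')$. Indeed, we may assume that $z'$ is not an ancestor of $z$, and then any other colour would make $z'$ free. Thus each edge of $G'[W_i]$ meeting $S_i$ has colour $\phi(z)$ for one of its ends $z\in S_i$, so
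\begin{equation}\label{treecount}
|S_i|\Bigl(D-\frac{|S_i|+1}{2}\Bigr)\leq\sum_{z\in S_i}\Bigl(\frac{d_{\phi(z)}(z)}{n}+o(1)\Bigr)D.
\end{equation}
As $d_c(z)\leq n/2$, this gives $|S_i|=(1-o(1))D$.

In (i), we are done if $S_1$ meets $Y$. Otherwise $|S_1|\leq4D/5$, so there is a free vertex, and one of its two paths extends to a vertex of $W_1\cap Y$.

In (ii), if $S_i$ had no free vertex, then the left side of~\eqref{treecount} would be $(1/2-o(1))D^2$. Non-owners satisfy $d_c(z)\leq0.3n$, so the right side is at most $(1/2-1/1000+o(1))D^2$. Hence there are free vertices $z_1\in S_1$ and $z_2\in S_2$. Take the edge $z_1z_2$ and, for each $i$, a path from $h_i$ to $z_i$ whose last colour is not the colour of $z_1z_2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Extending rainbow forests}\label{sec-ext}

We next give a condition under which a small rainbow forest extends to a rainbow spanning tree. The tree must use certain colours if the remaining graph is to stay admissible, and we record these as follows.

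\begin{defn}
A \emph{profile} is a vector $(p_c)$, indexed by the colours of $G$ and with sum $n-1$, such that, for each $c$,
\[
|p_c-e(G_c)/k|\leq n^{-0.005}\qquad\text{and}\qquad0\leq1-p_c\leq2(1-e(G_c)/k).
\]
A colour $c$ is \emph{optional} if $p_c<1$, and \emph{compulsory} otherwise.
\end{defn}

Given a profile, write $p(J)=\sum_{c\in J}p_c$, let $\Copt$ be the set of optional colours, and let $g=\sum_c(1-p_c)$. Then $G$ has $n-1+g$ colours, so each rainbow spanning tree misses exactly $g$ of them. We say that optional colours are \emph{scarce} if $|\Copt|<n^{0.05}$. Note that $p_c\geq1/(2\log n)$ for every colour, and $p_c\geq0.45$ for all but at most one.

We will reserve colours by matching them to \emph{clients}. A client is either a vertex which needs an edge, or a \emph{dummy}, which needs an optional colour to be left unused.

\begin{prop}\label{hall}
Fix a profile, and let $\Gamma$ be a bipartite graph between clients and colours. Suppose that each vertex client can distribute a weight of $1.8$ among its neighbours so that each colour $c$ receives at most $p_c+0.01$ in total. Suppose also that either there are no dummies, or there are $g$ dummies, all with the same neighbourhood $C$, where $\sum_{c\in C}(1-p_c)\geq g-n^{-0.05}$. Then $|N_\Gamma(S)|\geq1.1|S|$ for every set $S$ of clients.
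\end{prop}

\begin{proof}
Let $S$ contain $a$ vertex clients, and let $N=N_\Gamma(S)$. Then $1.8a\leq p(N)+0.01|N|$, which suffices if $S$ has no dummy. Otherwise $g\geq1$ and $C\subseteq N$, so $p(N)\leq|N|-0.99g$, and hence $|N|\geq1.78a+0.98g$.

Omitting the largest term from $\sum_{c\in C}(1-p_c)$ leaves more than $g-1$, and each remaining term is at most $0.55$. Thus $|C|>1+(g-1)/0.55$. As $|C|$ and $g$ are integers, it follows that $|N|\geq|C|\geq1.5g$. Combining our two bounds with weights $2/3$ and $1/3$ gives $|N|\geq1.1(a+g)$.
\end{proof}

A vertex $v$ is \emph{poor} in $G'$ if fewer than $n^{0.995}$ edges of $G'$ are light at $v$. A poor vertex may see very few colours, so a small forest could use all of them elsewhere.

\begin{prop}\label{poor}
An ample graph $G'$ has at most $5n^{0.995}$ poor vertices. For all but at most $n/40$ vertices $v$, at least $n/100$ edges of $G'$ are light at $v$.
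\end{prop}

\begin{proof}
For each colour $c$, at most $n^{0.1}$ vertices have $d_c(v)>n^{0.9}$. So at most $n^{1.2}$ edges are heavy at both ends. If each vertex of a set $S$ has fewer than $a$ light edges in $G'$, then $\binom{|S|}{2}\leq(a+n^{0.995})|S|+n^{1.2}$. Both claims follow.
\end{proof}

\begin{lemma}\label{extend}
Fix a profile. Let $G'$ be ample, with set of poor vertices $P$. Let $U\subseteq V$ satisfy $|U|\leq n^{0.994}$, and let $V^*=V\setminus(P\cup U)$. Let $F\subseteq G$ be a forest with at most $n^{0.02}$ edges. Suppose there is a rainbow graph $F^+$, with $F\subseteq F^+\subseteq F\cup G'$, such that
\begin{itemize}
\item each poor vertex has an $F^+$-neighbour in $V^*$, and
\item if optional colours are scarce, then $F^+$ misses at least $g$ of them.
\end{itemize}
Then there is a rainbow spanning tree $T$ with $F\subseteq T\subseteq F\cup G'$ which uses every compulsory colour, such that $\Delta(T)\leq7n^{0.995}$ and $\deg_T(u)\leq\deg_F(u)+3\log^4n$ for each $u\in U$.
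\end{lemma}

\begin{proof}
Let $f=n^{0.02}$. We choose three sets of edges in $G'$ with small degrees, and complete $F$ within their union.

First, take as clients the poor vertices with no $F$-neighbour in $V^*$, the vertices of $U\setminus P$ and, if optional colours are scarce, $g$ dummies. Join a poor client to the colours of its $G'$-edges to $V^*$, a client in $U\setminus P$ to the colours of its $G'$-edges to $V\setminus U$, and a dummy to $\Copt$. Each vertex client has at least $1.8k$ edges to $V^*$. Spreading its weight evenly over these edges, we see that Proposition~\ref{hall} applies.

Now delete the colours of $F$. Hall's condition still holds for sets of at least $10f$ clients. It holds for a smaller set containing a vertex of $U\setminus P$, since such a vertex has at least $n^{0.995}/2$ light edges to $V\setminus U$, and these have at least $n^{0.09}$ colours. For all other sets, it follows from the properties of $F^+$. So some matching covers the clients. This gives each vertex of $P$ an edge to $V^*$, possibly in $F$, and each vertex of $U\setminus P$ an edge to $V\setminus U$. Call these edges \emph{anchors}. They are distinct, and their union with $F$ is rainbow. If optional colours are scarce, this union misses a set $C^*$ of $g$ optional colours.

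Secondly, for each $v\in V^*$, choose a rainbow star in $G'$ with centre $v$ and $\lceil n^{0.05}\rceil$ leaves outside $U$, so that no vertex is a leaf more than $\sqrt n+1$ times. This can be done greedily: at most $2n^{0.55}$ vertices are ever used as a leaf at least $\sqrt n$ times, so $v$ always has $n^{0.995}/2$ light edges available.

Thirdly, choose a sample $H\subseteq G'$ such that
\begin{equation}\label{smallJ}
\rk(F\cup H_J)-e(F)\geq|J|\quad\text{for every set $J$ of at most $10f$ colours.}
\end{equation}
To do so, keep each edge of $G'$ with probability $\rho$. If~\eqref{smallJ} fails for a set $J$ of size $j$, then $H_J$ lies in the span, in the matroid of forests, of $F$ and fewer than $j$ other edges. There are at most $(2n)^jn^{2j}$ choices for $J$ and these edges. The span has $O(f^2)$ edges, so at least $jn/(5\log n)$ edges of $G'_J$ lie outside it. The probability that $H$ avoids them all is at most $\exp(-j\log^3n/5)$. By a union bound and Proposition~\ref{samples}(i), a suitable $H$ exists.

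Let $G''$ be the union of the anchors, the stars and $H$. Then $F\cup G''$ satisfies the degree bounds in the lemma. Take the direct sum of the matroid of forests, with $F$ contracted, and the uniform matroid of rank $g$ on the set $\Copt$. For each colour $c$ not on $F$, consider the set consisting of $G''_c$ and, if $c$ is optional, the element $c$. The number of these sets is $n-1+g-e(F)$, which is the rank of the matroid. So an independent transversal is a basis, and its edges complete $F$ to the required tree. By Theorem~\ref{rado}, it remains to show that each set $J$ of colours not on $F$ satisfies
\begin{equation}\label{radocond}
\rk(F\cup G''_J)-e(F)+g_J\geq|J|,\qquad\text{where }g_J=\min\{g,|J\cap\Copt|\}.
\end{equation}

Suppose that this fails. By~\eqref{smallJ}, $|J|>10f$, so $p(J)\geq4f$. As $g_J\geq\sum_{c\in J}(1-p_c)=|J|-p(J)$, we also have $\rk(H_J)<p(J)+f$. Spreading $p_c$ evenly over $H_c$, for each $c$, gives a balanced weighting. Proposition~\ref{slack}(i) therefore shows that $H_J$ has a component $S$ with more than $n-4f$ vertices. Hence $p(J)>n-1-5f$, so the set $Q$ of all colours outside $J$ has $p(Q)<5f$ and $|Q|\leq12f$.

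It follows that the star at each $v\in V^*$ has an edge to $S$ with colour in $J$. Thus one component of $F\cup G''_J$ contains $V^*$. Let $\ell$ be the number of other components. Each of them either contains a poor vertex or lies in $U\setminus P$, so it has a vertex whose anchor leaves the component. These $\ell$ anchors have distinct colours, which lie in $Q$ and are not on $F$. If optional colours are scarce, then $Q$ also contains at least $g-g_J$ colours of $C^*$. If they are not, then $g\leq1+0.55|\Copt|\leq|\Copt|-|Q|$, so $g_J=g$. In both cases $|Q|\geq e(F)+\ell+g-g_J$, and so
\[
|J|=n-1+g-|Q|\leq(n-1-\ell)-e(F)+g_J.
\]
This is~\eqref{radocond}, a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Rainbow trees with exchangeable edges}\label{sec-abs}

The absorber is made of trees in which a few edges can be exchanged for others of the same colour. We first construct one such tree, and then prove Lemma~\ref{absorb}.

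\begin{defn}
A \emph{slot} of colour $c$ is a non-empty set of at most $\log^{16}n$ edges of $G_c$, with a partition of their ends into two \emph{sides} so that each edge meets both sides. If $G$ has type~I, we also require that
\begin{itemize}
\item the owner of $c$, if there is one, is a vertex of the slot, and
\item each side has a designated \emph{leader}, and every other vertex $v$ of the side is a strong owner with $\kappa(v)\neq c$.
\end{itemize}
A spanning tree \emph{hosts} a set of slots with distinct colours if it has one edge from each slot and, once these edges are deleted, each side of each slot lies within a single component.
\end{defn}

All edges of a hosted slot join the same two of these components. Thus, in a rainbow spanning tree, we may simultaneously replace the edge from each hosted slot by any edge of that slot, and still have a rainbow spanning tree.

\begin{lemma}\label{host}
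Fix a profile, let $G'$ be ample, and let $U\subseteq V$ satisfy $|U|\leq n^{0.994}$. Let $\cS$ be a set of at most $n^{0.01}$ vertex-disjoint slots with distinct colours. If $G$ has type~II, let $\cB$ be a separated family of at least $n^{0.2}$ bridges. Then there is a rainbow spanning tree $T$ hosting some $\cS'\subseteq\cS$ with $|\cS'|\geq|\cS|/11$, such that
\begin{itemize}
\item apart from its edges in the slots of $\cS'$, it uses only edges of $G'$ and of the bridges in $\cB$,
\item it uses every compulsory colour, and
\item $\Delta(T)\leq7n^{0.995}$, and $\deg_T(u)\leq\log^{17}n$ for each $u\in U$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $P$ and $V^*$ as in Lemma~\ref{extend}. Let $X$ be the set of vertices of the slots, so that $|X|\leq n^{0.01+o(1)}$. In type~I, call the leaders \emph{terminals} and the other vertices of $X$ \emph{sources}. In types~II and~III, all vertices of $X$ are terminals and there are no sources. If $G$ has type~II and $|P|\geq n^{0.1}$, choose a set $P_0\subseteq P\setminus X$ of $\lceil n^{0.02}\rceil$ additional terminals. Otherwise, let $P_0=\emptyset$.

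Let $C_0=\{\kappa(v):v\text{ is a source}\}$. The slots are vertex-disjoint, so by the definition of a slot none of their colours is in $C_0$. As sources are strong owners, every other vertex lies in at most $|X|(n^{0.9}+1)=o(n)$ edges with colour in $C_0$, and
\begin{equation}\label{c0}
\sum_{c\in C_0}(1-p_c)\leq2|X|n^{0.9}/k\leq n^{-0.05}.
\end{equation}

\smallskip\noindent\emph{Drawing edges.}
In a first round, each $v\in P\setminus(X\cup P_0)$ draws $D$ edges, independently and uniformly, from its $G'$-edges to $V^*\setminus X$ with colours outside $C_0$. Let $C_1$ consist of the colours drawn, together with $\Copt$ if optional colours are scarce. Then $|C_1|\leq D|P|+n^{0.05}\leq n^{0.996}$.

Call $h\in V^*\setminus X$ a \emph{hub} if at least $n/200$ edges of $G'$ are light at $h$ and have colours outside $C_1$. In type~II, require also that $h$ is an owner and that $\kappa(h)$ is neither in $C_1$ nor the colour of a slot. Only $o(n^2)$ edges have colour in $C_1$. So, by Proposition~\ref{poor}, there are at least $(1-1/40-1/100-o(1))n\geq0.96n$ hubs.

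In a second round, each terminal $v$ draws $D$ edges in the same way from its $G'$-edges to hubs with colours outside $C_0$. If $v\in P_0$, we exclude the edges $vh$ of colour $\kappa(h)$. There are at most $n^{0.995}+n^{0.1}$ of these, as they have distinct colours and $v$ is poor.

Every draw is made from at least $0.9n\geq1.8k$ edges. No vertex which draws lies in $V^*\setminus X$, so an edge can be drawn only by one predetermined end. By Chernoff's bound, applied to each round, with high probability each colour $c$ is drawn at most $D(p_c+0.01)/1.8$ times in total. The second round has at most $n^{0.02+o(1)}$ draws. So, with high probability, they end at distinct hubs and, in type~II, none of them has colour $\kappa(h)$ where $h$ is the hub of another. Fix draws with these properties.

\smallskip\noindent\emph{Reserving colours.}
Form a bipartite graph $\Gamma$ by joining each vertex which drew edges to the colours it drew. If optional colours are scarce, add $g$ dummies joined to $\Copt\setminus C_0$. Giving each draw the weight $1.8/D$ and using~\eqref{c0}, we see that Proposition~\ref{hall} applies to $\Gamma$.

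Call a set $C$ of colours \emph{safe} if $\Gamma-C$ has a matching covering all clients. The empty set is safe. We claim that, if $C$ is safe, then $C\cup\{c\}$ is unsafe for at most $10|C|$ colours $c$. Indeed, by Hall's theorem, each such $c$ lies in $N_\Gamma(S)\setminus C$ for some set $S$ of clients with $|N_\Gamma(S)\setminus C|=|S|$. By submodularity, the union $S^*$ of all sets satisfying this equation also satisfies it. Then $1.1|S^*|\leq|S^*|+|C|$, so $|N_\Gamma(S^*)\setminus C|=|S^*|\leq10|C|$, as claimed.

Let $C_2$ be a maximal safe set of colours of slots, and let $\cS'$ consist of the corresponding slots. By the claim, $|\cS'|\geq|\cS|/11$. If $P_0\neq\emptyset$, add $|X|$ further colours to $C_2$, one at a time and keeping $C_2$ safe, where each is selected from the draws of a different vertex of $P_0$. This is possible by the claim, since $|C_2|\leq2|X|$ throughout, while the unselected vertices of $P_0$ have at least $n^{0.02}/2$ neighbours in $\Gamma$. Now fix a matching in $\Gamma-C_2$ covering the clients. For each vertex client, choose an edge which it drew in its matched colour, and call this edge its \emph{tether}. For a terminal $v$, let $h(v)$ be the hub at the end of its tether.

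\smallskip\noindent\emph{Choosing bridges.}
In type~II, we need a separated family of $|X|$ bridges which avoid $X$ and the hubs $h(v)$, $v\in X$. Their palettes should avoid the colours of $\cS'$ and all matched colours, except that a bridge may contain a tether as one of its edges.

If $P_0=\emptyset$, then $|P|<n^{0.1}$. So at most $n^{0.1+o(1)}$ vertices and colours are forbidden, and we can take the bridges from $\cB$. Otherwise, for each of the $|X|$ selected vertices of $P_0$, take its tether and an edge which it drew in the colour it contributed to $C_2$. These two edges end at distinct hubs. For each such hub $h$, the colour $\kappa(h)$ is not in $C_1$, is not the colour of a slot, and was not drawn in the second round. So these paths form the required family.

\smallskip\noindent\emph{Connecting the sides.}
We now apply Lemma~\ref{link} at most $2|X|$ times. Each time, let $Z$ consist of $P\cup U\cup X$ and the vertices of the second-round draws, the chosen bridges and the earlier paths. Let $C$ consist of $C_0\cup C_1\cup C_2$, the colours of the second-round draws and earlier paths, and the palettes of the chosen bridges. Then $|Z|,|C|\leq n^{0.999}$ and $|C\setminus C_1|\leq n^{0.03}$. Hence every hub in $Z$ is open, as it has at least $n/200-n^{0.93}$ light edges with colours outside $C$.

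To \emph{link} such a hub $h$ to an owner $w\in Z$, let $Y$ be the set of vertices joined to $w$ in $G'$ by an edge of colour $\kappa(w)$. Then $|Y|\geq0.6k-o(n)\geq n/4$. Take a path from $h$ to $Y\setminus Z$ by Lemma~\ref{link}(i), and add the edge from its end to $w$.

For each side of each slot in $\cS'$, let $v_0$ be its leader in type~I, and any of its vertices otherwise. For every other vertex $v$ of the side, do the following.
\begin{itemize}
\item In type~I, link $h(v_0)$ to the source $v$.
\item In type~II, take a new chosen bridge, with ends $w,w'$ say, and link $h(v_0)$ to $w$ and $h(v)$ to $w'$.
\item In type~III, join $h(v_0)$ to $h(v)$ using Lemma~\ref{link}(ii).
\end{itemize}
Together with the bridges used and the tethers of the terminals in the slots of $\cS'$, these paths form vertex-disjoint trees, one containing each side. Add one edge from each slot in $\cS'$ to get a forest $F$. It has at most $n^{0.01+o(1)}$ edges and maximum degree at most $\log^{16}n+2$, and every rainbow spanning tree containing $F$ hosts $\cS'$.

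Form $F^+$ from $F$ by adding all the other tethers and, for each source $v$ in a slot of $\cS\setminus\cS'$, an edge of $G'$ with colour $\kappa(v)$ from $v$ to $V^*$. By the choices above, $F^+$ is rainbow and misses the colours matched to dummies. Each poor vertex either has a tether or is a source, so it has an $F^+$-neighbour in $V^*$. Lemma~\ref{extend} now gives the required tree.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{absorb}]
If $G$ has type~I, let $I$ be the set of vertices which are not strong owners. Otherwise, let $I=\emptyset$. As $|I|\leq n^{0.45}$, the graph $M\cup G[I]$ is thin. Put each edge of $G$ outside it, independently, into at most one of $H_1,\ldots,H_{s+t}$, choosing each with probability $\rho$. By Proposition~\ref{samples}(i), we may assume that these graphs are all samples. Their union $R$ satisfies $\Delta(R)\leq\log^{16}n$ and $y_c\leq e(R_c)\leq\log^{16}n$ for each $c$.

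\smallskip\noindent\emph{The slots.}
For each colour $c$ in turn, we choose a \emph{buffer} $B_c\subseteq G_c\setminus M$ with $e(R_c)$ edges. Let $Z_c$ consist of $I$, the ends of the edges of $R_c$, and the vertices in at least $n^{0.6}$ earlier buffers. Then $|Z_c|\leq2n^{0.45}$. If $G_c\setminus M$ has maximum degree at least $\sqrt n$, let $B_c$ be a star centred at a vertex of maximum degree, with leaves outside $Z_c$. Note that if $c$ has an owner, then this case applies and the owner is the centre. Otherwise, $G_c\setminus M$ has a matching with at least $n^{0.49}$ edges, and we let $B_c$ be a matching avoiding $Z_c$. The union $B$ of the buffers is edge-disjoint from $R$. A vertex is the centre of at most $\sqrt n$ of the stars, so it lies in at most $2n^{0.6}$ buffers.

Fix a bijection $e\mapsto b_e$ from $R_c$ to $B_c$. The slots of colour $c$ are the pairs $\{e,b_e\}$ for $e\in R_c$, together with $e(R_c)-y_c$ copies of $B_c$. To define their sides, call a vertex \emph{plain} if it is neither in $I$ nor the centre of $B_c$ (when $B_c$ is a star). For a copy of $B_c$, take any bipartition. If $e$ meets $b_e$, then it does so in the centre, and we take the unique bipartition. If $e$ and $b_e$ are disjoint, then each has a plain end, since $e$ does not lie inside $I$; put these two ends on opposite sides. In every case, each side has at most one vertex which is not plain. In type~I, each plain vertex $v$ is a strong owner with $\kappa(v)\neq c$, so we can choose leaders as the definition requires.

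There are $n^{1+o(1)}$ slots, and each shares a vertex or a colour with at most $n^{0.7}$ slots, itself included. Also, $\Delta(R\cup B)\leq n^{0.7}$. In type~II, apply Proposition~\ref{bridges} to $M\cup R\cup B$ to get families of bridges $\cB_1,\cB_2,\ldots$.

\smallskip\noindent\emph{The trees.}
We use Lemma~\ref{host} repeatedly to find trees $T_1,T_2,\ldots$, assigning each slot to one tree which hosts it. Suppose that $T_1,\ldots,T_i$ have been found, where $i<n^{0.992}$, and that $N>0$ slots are unassigned. Let $u_c$ be the number of these trees using the colour $c$, and set
\[
a_c=e(G_c)-y_c-u_c,\qquad k_i=k-t-i,\qquad p_c=a_c/k_i.
\]
We maintain $a_c\leq k_i$, which holds initially by~\eqref{quota}. We have $\sum_ca_c=k_i(n-1)$ and $k_i-a_c\leq k-e(G_c)$, and also $|p_c-e(G_c)/k|=O(n^{-0.008})$. So $(p_c)$ is a profile.

Let $U$ be the set of vertices with degree at least $n/\log n$ in $T_1\cup\dots\cup T_i$. Then $|U|\leq2i\log n\leq n^{0.994}$. As $U$ was defined in the same way at each earlier step, this union has maximum degree at most
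\[
n/\log n+7n^{0.995}+i\log^{17}n\leq2n/\log n.
\]
Form $G'$ from $G$ by deleting $M$, $R$, $B$, all the bridges in $\cB_1,\cB_2,\ldots$, and $T_1,\ldots,T_i$. Each family of bridges is a rainbow forest with maximum degree at most $2$. Moreover, $\Delta(M)\leq k/\log n$ and $e(M_c)\leq2e(G_c)/\log n$. Hence $G\setminus G'$ is thin. The non-edges of $G'$ are covered by $O(n^{0.992})$ forests, a graph with maximum degree at most $n^{0.7}+1$, and $M$, which has at most $\min\{n,|S|^2\}\leq\sqrt n|S|$ edges in any set $S$. Thus $G'$ is ample.

Greedily choose $\min\{\lfloor n^{0.01}\rfloor,\lceil N/n^{0.7}\rceil\}$ unassigned slots which are vertex-disjoint and have distinct colours. Lemma~\ref{host}, applied with $\cB_{i+1}$ in type~II, gives a tree $T_{i+1}$ hosting a set of at least $1/11$ of them, which we assign to it. This tree uses every colour with $a_c=k_i$, so our inequality is maintained. There are at most $n^{0.99+o(1)}$ steps in which $\lfloor n^{0.01}\rfloor$ slots are chosen. Every other step reduces $N$ by at least a fraction $1/(11n^{0.7})$. Therefore, all the slots are assigned after $m<n^{0.992}$ steps.

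\smallskip\noindent\emph{The absorber.}
Let $F_i$ be $T_i$ without its edges in the slots assigned to it. The forests $F_1,\ldots,F_m$ are edge-disjoint and avoid $M\cup R\cup B$. Let
\[
A=R\cup B\cup F_1\cup\dots\cup F_m,
\]
so that $\Delta(A)=o(n)$. There are $2e(R_c)-y_c$ slots of colour $c$. With the final values of $u_c$ and $a_c$, we thus have
\[
e(A_c)=2e(R_c)+u_c-(2e(R_c)-y_c)=u_c+y_c.
\]
So $G\setminus A$ has $a_c\leq k-t-m$ edges of each colour $c$, and $(k-t-m)(n-1)$ edges in total. This proves (i).

For (ii), let $R'\subseteq R$ have exactly $y_c$ edges of each colour $c$. Fill the slot $\{e,b_e\}$ with $b_e$ if $e\in R'$, and with $e$ otherwise. This uses all of $R_c\setminus R'$ and leaves $e(R_c)-y_c$ edges of $B_c$. Put one of these into each copy of the slot $B_c$. Each edge of $(R\setminus R')\cup B$ now fills exactly one slot. Adding to each $F_i$ the edges which fill its slots decomposes $A\setminus R'$ into $m$ rainbow spanning trees.
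\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} S.~Akbari and A.~Alipour, Multicolored trees in complete graphs, \emph{J. Graph Theory} 54 (2007), 221--232.

\bibitem{BLM} J.~Balogh, H.~Liu and R.~Montgomery, Rainbow spanning trees in properly coloured complete graphs, \emph{Discrete Appl. Math.} 247 (2018), 97--101.

\bibitem{BH} R.~A.~Brualdi and S.~Hollingsworth, Multicolored trees in complete graphs, \emph{J. Combin. Theory Ser. B} 68 (1996), 310--313.

\bibitem{CHH} J.~M.~Carraher, S.~G.~Hartke and P.~Horn, Edge-disjoint rainbow spanning trees in complete graphs, \emph{European J. Combin.} 57 (2016), 71--84.

\bibitem{Edm} J.~Edmonds, Submodular functions, matroids, and certain polyhedra, in \emph{Combinatorial Structures and their Applications}, Gordon and Breach, 1970, 69--87.

\bibitem{GKMO} S.~Glock, D.~K\"uhn, R.~Montgomery and D.~Osthus, Decompositions into isomorphic rainbow spanning trees, \emph{J. Combin. Theory Ser. B} 146 (2021), 439--484.

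\bibitem{Horn} P.~Horn, Rainbow spanning trees in complete graphs colored by one-factorizations, \emph{J. Graph Theory} 87 (2018), 333--346.

\bibitem{KKS} A.~Kaneko, M.~Kano and K.~Suzuki, Three edge-disjoint multicolored spanning trees in complete graphs, manuscript, 2002.

\bibitem{MPS} R.~Montgomery, A.~Pokrovskiy and B.~Sudakov, Decompositions into spanning rainbow structures, \emph{Proc. London Math. Soc.} 119 (2019), 899--959.

\bibitem{PS} A.~Pokrovskiy and B.~Sudakov, Linearly many rainbow trees in properly edge-coloured complete graphs, \emph{J. Combin. Theory Ser. B} 132 (2018), 134--156.

\bibitem{Rado} R.~Rado, A theorem on independence relations, \emph{Quart. J. Math. Oxford} 13 (1942), 83--89.

\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006), 229--251.

\bibitem{Sch} A.~Schrijver, \emph{Combinatorial Optimization: Polyhedra and Efficiency}, Springer, 2003.

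\bibitem{SS} D.~A.~Spielman and N.~Srivastava, Graph sparsification by effective resistances, \emph{SIAM J. Comput.} 40 (2011), 1913--1926.

\bibitem{Suz} K.~Suzuki, $(g,f)$-Chromatic spanning trees and forests, arXiv:1809.10355, 2018.

\bibitem{Tropp} J.~A.~Tropp, Freedman's inequality for matrix martingales, \emph{Electron. Commun. Probab.} 16 (2011), 262--270.

\bibitem{Xu} B.~Xu, Nearly optimal packings of equally sized rainbow forests, arXiv:2609.29351, 2026.

\end{thebibliography}

\end{document}
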